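# On the scaling limit of maps with a girth constraint in arbitrary genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study random maps of genus $g\ge1$ with $n$ faces of bounded even degrees and no contractible cycle shorter than $2b$. For every $g$ and every $b\ge2$ we prove that these maps, rescaled by an explicit multiple of $n^{-1/4}$, converge to the Brownian surface of genus $g$. The same holds when all cycles shorter than $2b$ are forbidden. We also show that the Brownian surface is obtained from the Brownian sphere by cutting along $3g$ geodesics, regluing, and biasing by the inverse volume of the dual ball of the stable norm. The proofs match a lower bound coming from Bernardi–Fusy mobiles with Budd's enumeration of essentially irreducible maps.

## 1 Introduction

The enumeration of maps without short cycles is by now well developed. Bernardi and Fusy [BF] encoded planar maps of any girth by decorated trees, and Bouttier and Guitter [BG] counted irreducible maps by substitution. Budd [Bu1] extended the substitution to every genus by imposing the constraint on the universal cover. His formulas count these maps but do not describe their shape, because they relate them to ordinary maps through weights that need not be positive. He also points to the lack of tree-like encodings beyond the torus, which was treated in [FL].

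Large planar quadrangulations converge to the Brownian sphere [LG2, Mi], and bipartite quadrangulations of genus $g$ converge to the Brownian surface $\mathbf S_g$ of Bettinelli and Miermont [BM]. Addario-Berry and Albenque [AA] proved that simple planar triangulations and quadrangulations also converge to the Brownian sphere. In positive genus, the closest result in the literature is that of Beffara, Huynh and Lévêque [BHL]. They obtained subsequential limits for essentially simple triangulations of the torus, without identifying them.

In this work we identify the limit for every genus and every even girth.

### 1.1 Main results

All maps are orientable and are counted with a factor $1/|\mathrm{Aut}|$. The *essential girth* of a map is the girth of its universal cover. Its *systole* is the length of a shortest non-contractible cycle.

Fix $b\ge2$ and non-negative weights $x_b,\dots,x_\Delta$, not all zero. A face of degree $2k$ has weight $x_k$, and other degrees are forbidden. Let $F_{g,n}$ be the total weight of the genus-$g$ maps with $n$ faces and essential girth at least $2b$. In the language of [Bu1], these are the essentially $(2b-2)$-irreducible maps without faces of degree $2b-2$. Let $\mathfrak m_{g,n}$ be such a map, sampled proportionally to its weight.

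To describe the scaling we introduce
$$
J(r)=\sum_{p\ge1}\frac{(-1)^{p-1}}{b-1}\binom{b-1}{p}\binom{b-1}{p-1}r^p,\qquad
\Phi(r)=\sum_k x_k\binom{2k-1}{k-b}(1+r)^{k+b-1}.
$$
Let $r_c$ be the smallest positive critical point of $J/\Phi$. Multiplying all weights by a constant does not change $\mathfrak m_{g,n}$, so we assume throughout that $J(r_c)=\Phi(r_c)$. Set
$$
R=1+r_c,\qquad \kappa=J(r_c),\qquad \chi=\Phi''(r_c)-J''(r_c),\qquad \sigma^4=\frac{4R^2\chi}{9\kappa}.
$$

**Theorem 1.** *Let $g\ge1$. Equip the vertex set of $\mathfrak m_{g,n}$ with the uniform probability measure and the graph distance divided by $\sigma n^{1/4}$. As $n\to\infty$, this space converges in distribution to $\mathbf S_g$ in the Gromov–Hausdorff–Prokhorov topology.*

*Moreover, $n^{1/4}$ divided by the systole is tight. The convergence therefore also holds for maps in which every cycle, contractible or not, has length at least $2b$.*

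For simple quadrangulations the formula gives $\sigma^4=8/3$, the planar constant of [AA].

The proof passes through a description of the Brownian surface. In Section 5.1 we construct a space $\mathbf X_g$ by cutting the Brownian sphere along the geodesics from $3g$ random points to a further random point, and regluing so that the $3g$ points are identified in triples. Let $\mathcal V$ be the volume of the set of real cohomology classes whose value on each closed curve in $\mathbf X_g$ is at most its length. Let $t_g$ be the constant of [BC], so that there are $\sim t_g n^{5(g-1)/2}12^n$ rooted bipartite quadrangulations of genus $g$ with $n$ faces.

**Theorem 2.** *For $g\ge1$ and every bounded continuous function $\phi$,*
$$
\mathbb E[\phi(\mathbf S_g)]=\frac{t_0}{g!\,(8\sqrt2)^g\,t_g}\;\mathbb E\!\left[\frac{\phi(\mathbf X_g)}{\mathcal V}\right].
$$

### 1.2 Questions

1. **Does Theorem 1 extend to odd degrees, and to irreducible maps with faces of the minimal degree?** Neither case is covered here.
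2. **What happens when $b$ grows with $n$?** This regime should lead to the irreducible metric maps of [Bu2].

### 1.3 Outline

We do not construct a bijection. In Section 2 we close a mobile of genus $g$ into a map with a hole that absorbs the Euler characteristic. A given map is produced many times. Section 3 collects the enumeration and the scaling limit of tree mobiles, and Section 4 treats the sphere. In Section 5 we bound the multiplicities and obtain a lower bound on the number of maps that resemble a Brownian surface. This bound agrees with Budd's enumeration, constant included, so almost no map is missed.

Several ideas are borrowed. The mobiles are those of [BF], used on the torus in [FL]. The comparison of leftmost paths with geodesics follows [AA]. The rerooting argument is from [LG2], cutting along geodesics is from [LG2, BM], and the gluing of triples is from [Ch2].

## 2 Mobiles and their closure

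### 2.1 The closure

A *mobile* of genus $g$ is a one-face map of genus $g$ with black and white vertices. Black vertices may carry dangling half-edges, called *buds*, and have even degree, buds included. Every other half-edge has an integer *charge*, positive at a white vertex and equal to $0$ or $-1$ at a black vertex. The charges add up to

- $b-1$ on each edge,
- $b$ at each white vertex,
- $b-k$ at a black vertex of degree $2k$, which has weight $x_k$.

Since $b\ge2$, no edge joins two black vertices, and a charge $-1$ lies opposite a white leaf.

Put $m=(2g-1)b$. Adding up the charges and using Euler's formula shows that there are $2m$ more white corners than buds. Walk around the mobile with the face on the left and list the white corners as a periodic sequence $(c_i)$. Define labels by
$$
Y_{i+1}-Y_i=\#\{\text{buds between }c_i\text{ and }c_{i+1}\}-1 .
$$
The *successor* of $c_i$ is the first later corner with label $Y_i-1$. Draw an *arc* from each white corner to its successor. If $g=0$, some corners have no successor. In that case we first draw in the face a cycle of new vertices $y\in\mathbb Z/2b$, with arcs $y\to y-1$, and join such a corner $c_i$ to the vertex $Y_i-1$.

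The arcs can be drawn without crossings. The two arcs along the sides of a white–white edge are merged into one edge. If $c_i$ and $c_{i+1}$ are separated by a black corner with $j$ buds, then the arc from $c_i$ and the $j$ arcs leading from $c_{i+1}$ to its endpoint enclose a sector with $j+1$ sides.

The arcs therefore form a genus-$g$ map, the *closure*, with a face of degree $2k$ for each black vertex of degree $2k$. There is one more face, the *hole*, of degree $2|m|$. It is bounded by the new cycle if $g=0$, and otherwise by the arcs that no other arc passes over.

The half-edge following $c_i$ passes its charge $q$ to the arc leaving $c_i$, and the opposite half-edge passes its charge to the reversed arc. Write $q_\pm$ for the positive and negative parts. For oriented edges $e$ we then have
$$
\sum_{e\text{ leaving }v}q_+(e)=b,\qquad \sum_{f\text{ left of }e}q_-(e)=\tfrac12\deg f-b,\qquad q(e)+q(\bar e)=b-1, \tag{1}
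$$
except at the hole. If $g\ge1$, then $q_-=0$ along the hole. If $g=0$, the new vertices and edges are regarded as part of the hole and have charge zero.

### 2.2 Slack

Identify an oriented edge $e$ with the corner on its left at its origin. The *corner graph* has these corners as nodes, with two moves out of each:

- a *turn*, which crosses $e$ clockwise and has length $0$ and *slack* $q_+(e)$;
- a *step*, which runs along $e$ and has length $1$ and slack $q_-(e)$.

This directed graph is drawn on the surface and has one cell for each vertex, face and edge of the map. Vertex cells are directed clockwise and face cells counterclockwise, while the four sides of an edge cell alternate in direction. Each node meets two edge cells, one between its incoming moves and one between its outgoing moves. Every simple path of the map gives a simple directed path of the same length.

A *ray* is a directed path that steps when $e$ is an arc and turns otherwise. Rays have zero slack, follow successors, and end up circling the hole.

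In the next two lemmas we work in the universal cover. For $g=0$, discs are understood not to contain the hole.

**Lemma 3.**

1. *A simple directed cycle of length $\ell$ running counterclockwise around $j$ holes has slack $\ell/2-b-j(m-b)$.*
2. *Let a piece $P$ of a ray and a directed path $\pi$ have the same start and end, and together bound a disc without holes. Then $|P|\le|\pi|+4b$. If the moves of the ray just before and just after $P$ lie outside the disc, then $|P|\le|\pi|$.*
3. *A piece of ray of length $\ell$ can be retraced backwards with slack $\ell+O(1)$.*

*Proof.* Let $\theta$ be slack minus half the length. By (1), the counterclockwise sum of $\theta$ is $-b$ around a vertex or face cell, $b$ around an edge cell, and $-m$ around a hole. The sum around a disc with $j$ holes is thus $-b\iota-j(m-b)$. Here $\iota$ is the number of vertex and face cells in the disc, holes included, minus the number of edge cells.

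Call a boundary node a *cusp* if the direction of the boundary moves reverses there. A cusp is *convex* if the disc meets it in a single cell, and *concave* otherwise. Euler's formula gives
$$
\iota=1-\tfrac12(\#\text{convex}-\#\text{concave}).
$$
In (1) there are no cusps. In (2) there are two, so $\iota\le2$, and both are convex under the extra hypothesis. Since $P$ has zero slack and $\pi$ has non-negative slack, $|P|\le|\pi|+2b\iota$.

For (3), note that a ray never backtracks, because both charges on an edge carrying two arcs are less than $b$. Return along the other side of the ray. At each vertex this crosses exactly the edges that the ray neither uses nor crosses. By the relations (1), the slack is $b\ell-(b-1)\ell+O(1)$. ∎

Two mobiles with the same closure give two slack functions on the same corner graph. By (1) their difference is a cocycle, which defines a class in the integer cohomology of the surface.

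**Lemma 4.**

1. *The closure has essential girth at least $2b$. For $g\ge1$, a cycle around a hole has length at least $2m$. If that cycle is shorter than the systole, equality holds only for the contour of the hole.*
2. *Two mobiles with the same closure and zero difference class are equal.*

*Proof.* The inequalities follow from Lemma 3(1), applied to the directed cycle that runs along the inside of the given cycle.

In case of equality this directed cycle has zero slack. Wherever it turns we have $q_+=0$, so the ray turns too. Rays can therefore leave it only by turning, that is, outwards. If it is not the contour of the hole, it follows that every ray ending at this hole starts strictly inside it. But some lift of every corner starts such a ray. This is impossible when the cycle is shorter than the systole, since it then bounds an embedded disc.

For (2), the difference of slacks is the gradient of a function on the nodes. This function is constant around the hole. It is non-decreasing along the rays of one mobile and non-increasing along those of the other, so it is constant. The charges thus agree. They determine the mobile: a positive half-edge is attached to the origin of $e$, and a non-positive one to the face on its left. ∎

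### 2.3 Filling the hole

Fix a planar map $H$ with a simple boundary of length $2|m|$, girth at least $2b$, and inner faces of positive total weight $w(H)$. To construct one, take $k$ with $x_k>0$. If $|m|<k$, glue two $2k$-gons along $2k-|m|$ consecutive edges. Otherwise start from one $2k$-gon and repeatedly glue another along $k-1$ consecutive boundary edges.

An *occurrence* of $H$ in a map is an injective assignment of the faces of $H$ that respects their gluings. We count occurrences with weight $1/(2|m|\,w(H))$. Summing over maps with a marked occurrence is then the same as summing over the maps with a hole obtained by deleting its interior.

For a set $A$ of faces, let $p(A)$ be the number of edges with exactly one side in $A$. Then
$$
p(A)+p(A')\ge p(A\cap A')+p(A\cup A'). \tag{2}
$$
For $g\ge1$, call an occurrence *$K$-tight* if it has $p=2m$ and every strictly larger connected set of at most $K$ faces has $p>2m$.

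**Lemma 5.** *Gluing $H$ into the hole of a closure gives a map of essential girth at least $2b$, provided $g=0$ or the systole is large enough. If $g\ge1$ and the systole is large enough in terms of $K$, the new occurrence is $K$-tight.*

*Proof.* A cycle shorter than $2b$ in the cover must use an inner edge of a copy $A'$ of $H$, and it can meet only one copy. Let $A$ be its inside. For $g=0$, choose the side so that $A\cup A'$ misses a face. Lemma 4 gives $p(A\cup A')\ge 2|m|=p(A')$. By (2), $p(A)\ge p(A\cap A')\ge2b$, a contradiction. Tightness follows from Lemma 4(1). ∎

## 3 Generating functions and random trees

### 3.1 Planted mobiles

Let $V_j$ be the generating function of planted subtrees hanging from a half-edge of charge $j$, with $z$ marking black vertices. Put $r=V_0$ and $U=\sum_{j\ge1}V_ju^j$. As in [BF], decomposition at the top vertex gives
$$
V_{-1}=1,\qquad V_j=[u^{j+1}]\frac1{1-U}\quad(0\le j\le b-2),\qquad V_{b-1}=z\Phi(r). \tag{3}
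$$
Continued to all $j$, the middle recursion reads $U=u(1-U)(r+U)$. Lagrange inversion then gives $V_{b-1}=J(r)$.

Hence $W=J^{-1}$ counts planted white components, hanging from a charge $0$, by their number of black children. In particular $W$ has non-negative coefficients. Since $J$ is a polynomial, $W'$ blows up at the radius of convergence of $W$, if that is finite. The equation $V_{b-1}=z\Phi(W(V_{b-1}))$ therefore has its critical point at $z=1$, $V_{b-1}=\kappa$, strictly inside that radius.

Call a black vertex together with its child white components a *block*. The blocks form a critical aperiodic Galton–Watson tree with offspring generating function $\Phi(W(\kappa y))/\kappa$. Block sizes have exponential tails, and the offspring variance is $\kappa\chi/J'(r_c)^2$. By the standard theory [FS, Section VII.3],
$$
r_c-r(z)\sim\sqrt{2\kappa(1-z)/\chi},\qquad a_n:=[z^n]r(z)\sim\sqrt{\frac{\kappa}{2\pi\chi}}\;n^{-3/2}.
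$$
Also $r_c<1$, because $1/r_c\ge J'/J=\Phi'/\Phi\ge(2b-1)/R$ at $r_c$.

Tree mobiles with a marked, unweighted black vertex of degree $2k$ have generating function
$$
\binom{2k-1}{k-b}\frac{(1+r)^{k+b}}{k+b}. \tag{4}
$$
So the total weight of tree mobiles with $n$ black vertices is $T_n\sim\kappa a_n/n$.

### 3.2 The number of maps

We use two known results.

First, consider planar maps with two marked, unweighted faces of degrees $2k$ and $2l$. Require the cycles separating these faces to have length at least $2c$, and all other cycles to have length at least $2b$. By [BF, Section 6], their generating function is
$$
\binom{2k-1}{k-c}\binom{2l-1}{l-c}\frac{(1+r)^{k+l}}{k+l}. \tag{5}
$$
For $l=c=b$ this equals (4). Together with Lemma 4, this recovers the theorem of [BF] that the closure is a bijection from tree mobiles to planar maps of girth $2b$ with a hole of degree $2b$.

Second, by [Bu1, Sections 3.3–3.4], which builds on [Ey], the series $\sum_nF_{g,n}z^n$ equals $-\frac1{12}\log M_0$ for $g=1$. For $g\ge2$ it equals
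$$
\text{const}-M_0^{2-2g}\,\tilde P_g(M_1/M_0,\dots,M_{3g-3}/M_0).
$$
The polynomial $\tilde P_g$ does not depend on $b$ or the weights, and has degree $3g-3$ when its $p$-th variable has degree $p$. The moments $M_p$ are polynomials in $z$ and $(1+r)^{\pm1}$, with
$$
M_0=(1+r)^{2-b}(J'-z\Phi'),\qquad M_1=\tfrac23(1+r)^{3-b}(J''-z\Phi'')+\tfrac23(b-1)(b-2)M_0 .
$$
These formulas also hold for $b=1$, with $J(r)=r$.

**Proposition 6.** *With $\Theta=R^{2b-1}\chi^{1/2}\kappa^{-5/2}$,*
$$
F_{0,n}\sim\frac{\kappa^2R^{1-2b}a_n}{n^2},\qquad F_{g,n}\sim\frac{t_g}{t_0}\bigl(2\sqrt2\,\Theta\,n^{5/2}\bigr)^gF_{0,n}.
$$

*Proof.* The first estimate follows by summing (5) with $c=b$ against $x_kx_l$.

The series $r(z)$ is analytic in a domain extending beyond the unit circle, indented at $z=1$. In such a domain neither $1+r$ nor
$$
J'-z\Phi'=\bigl(1-z(\Phi\circ W)'\bigr)/W'
$$
vanishes. At $z=1$ we have $M_0\sim R^{2-b}\sqrt{2\kappa\chi(1-z)}$ and $M_1\to-\frac23R^{3-b}\chi$. For $g\ge2$, the most singular term is a universal multiple of $M_1^{3g-3}M_0^{5-5g}$. Singularity analysis gives, for all $g$,
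$$
F_{g,n}\sim c_g\,\Theta^{g-1}n^{5(g-1)/2-1}
$$
with a universal constant $c_g$.

To find $c_g/c_0$, take unconstrained quadrangulations, for which $b=1$ and $\Theta=\sqrt2$. Asymptotically a fraction $4^{-g}$ of them is bipartite [Ch1], so $F_{g,n}/F_{0,n}\sim4^g(t_g/t_0)n^{5g/2}$. ∎

### 3.3 Labels and local statistics

Let $\mathbf e$ be a normalized Brownian excursion. Given $\mathbf e$, let $Z$ be the centered Gaussian process with covariance $\min_{[s,t]}\mathbf e$. Let $\mathfrak t_n$ be a random tree mobile with $n$ black vertices, rooted at a uniform one. We parametrize its white corners by the circle $\mathbb R/\mathbb Z$.

**Proposition 7.** *The suitably rescaled height function of the tree of blocks and the label function $Y/(\sigma n^{1/4})$ of $\mathfrak t_n$ converge jointly in distribution to $(\mathbf e,Z)$, for the uniform norm.*

*Proof.* Apart from a part of tight size at the root, $\mathfrak t_n$ is a Galton–Watson tree of blocks conditioned on its size. All blocks have size $O(\log n)$ with high probability. By the law of large numbers, the order of the white corners and the contour order of the blocks give asymptotically the same parametrization.

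We apply [ADGM, Theorem 1.1], whose tail conditions hold because block sizes have exponential tails. It gives the convergence with label scale $(4\beta^4n/v)^{1/4}$, where $v$ is the offspring variance. The requirement is that the displacement from a size-biased parent to a uniform child is centered with variance $\beta^2$.

By induction, going around a subtree that hangs from a charge $j$ at a white vertex increases the label by $2j$. At a black vertex such a subtree counts as $2j+1$ buds. Assign to a black vertex the mean of the two labels flanking its parent edge. The displacement to a black child is then a sum of two independent terms, each symmetric under reflection.

*The black term.* At a vertex of degree $2k$, arrange $k+b-2$ terms $+1$ and $k-b$ terms $-1$ uniformly, and cut at a uniform position. The black term is half the difference of the two sums. Its variance is $\frac13\bigl(k+b-2+(b-1)(b-2)\bigr)$. Averaging over $k$ gives
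$$
\tfrac13\bigl(R\,\Phi''/\Phi'+(b-1)(b-2)\bigr).
$$

*The white term.* Each white vertex on the way contributes the difference of the charges on its two sides. Put $G=1/(1-U)$ and
$$
\Lambda_\theta=\frac{u}{G(ue^\theta)G(ue^{-\theta})-u},\qquad\text{so that}\quad \Lambda_0=\partial_rU.
$$
Linearizing (3) shows that the white term has moment generating function $[u^{b-1}]\Lambda_0\,/\,[u^{b-1}]\Lambda_\theta$. Substituting $u=U/((1-U)(r+U))$ verifies the identity
$$
\partial_\theta^2\Lambda_\theta\big|_{\theta=0}
=-\frac{2rU^2(1-U)^2(r+U)^2(r+2U-U^2)}{(r+U^2)^5}
=\tfrac13\bigl((1+r)\partial_r^2U+u^2\partial_u^2\partial_rU\bigr).
$$
The variance of the white term is therefore $-\frac13\bigl(RJ''/J'+(b-1)(b-2)\bigr)$.

Since $\Phi'=J'$ at $r_c$, we get $\beta^2=R\chi/(3J')$ and $4\beta^4/v=\sigma^4$. ∎

**Lemma 8.** *Let $\psi$ be a bounded function of a face that depends only on a ball of fixed radius around it in the dual map. There is a constant $\lambda$, the* density *of $\psi$, with the following property. For every interval $I$ of the circle, the sum of $\psi$ over the faces of the closure of $\mathfrak t_n$ first visited in $I$ is $(\lambda|I|+o(1))n$ in probability. White vertices are equidistributed in the same sense.*

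*Proof.* In depth-first order, the blocks are independent variables conditioned on an event of polynomial probability. The claim therefore holds for white vertices. It also holds for any function of a black vertex that is determined by an ancestral subtree of bounded size.

Such functions approximate $\psi$. Indeed, the ancestors of a typical black vertex form the spine of the infinite fringe tree [Al]. Along this spine the labels perform a non-degenerate symmetric random walk, so they are unbounded below both before and after the vertex. The faces incident to an arc are determined by the contour between the nearest lower labels on either side. Hence every finite ball in the dual map is almost surely determined by a finite ancestral subtree. ∎

## 4 The planar case

### 4.1 Distances

For a function $f$ on the circle, put
$$
D_f(s,t)=f_s+f_t-2\max\Bigl(\min_{[s,t]}f,\min_{[t,s]}f\Bigr).
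$$
Write $s\sim t$ if $D_{\mathbf e}(s,t)=0$. The Brownian sphere is defined by the largest pseudo-metric $D\le D_Z$ that vanishes on $\sim$. We use the following facts from [LG1, LG2, LGP].

- **(B1)** $D(s,t)=0$ if and only if $s\sim t$ or $D_Z(s,t)=0$.
- **(B2)** A time that is $\sim$-equivalent to another time is not a one-sided local minimum of $Z$. A uniform time is almost surely of neither kind.
- **(B3)** For independent uniform times $\xi,\xi'$, the distance $D(\xi,\xi')$ has the same law as $Z_\xi-\min Z$.

**Proposition 9.** *Jointly with Proposition 7, the distance in the closure of $\mathfrak t_n$, divided by $\sigma n^{1/4}$, converges uniformly to $D$. The filled closure and $\mathfrak m_{0,n+|H|}$ are at total variation distance $o(1)$, where $|H|$ is the number of inner faces of $H$.*

*Proof.* By Section 3.2 and Lemma 5, the filled closure is $\mathfrak m_{0,n+|H|}$ biased by the number of occurrences of $H$, with a uniform occurrence marked. Take $k=l=c=b$ in (5) and divide by $nT_n$. This shows that the occurrences have density $R^{2b-1}/\kappa$. By Proposition 6 this is also the limit of $T_n/(nF_{0,n})$, so the bias tends to $1$. This proves the second claim.

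Following two rays until they merge bounds distances by $D_Y+O(1)$. The rescaled distances are therefore tight, and every subsequential limit $d$ satisfies $d\le D_Z$. Corners in the same block are at distance $O(\log n)$, so $d$ vanishes on $\sim$. Hence $d\le D$.

Next we show that rays are almost geodesic. Let $f$ be a uniform face, and let $P$ be the ray from a corner of $f$ to the hole. Let $\pi$ be a geodesic from that corner to the hole, continued along the hole to the end of $P$. Cut $\pi$ at its visits to $P$ in the corner graph.

Consider a piece that leaves $P$ and returns further along it. By Lemma 3(2), it is at least as long as the part of $P$ it bypasses, with two kinds of exception. Either the piece is the first or last one, or it forms with $P$ a closed curve separating $f$ from the hole. An exceptional piece gains at most $4b$.

At most $|\pi|/K$ pieces are longer than $K$. Each shorter separating piece lies within distance $O(K)$ of a separating cycle of length at most $2K+4b$. Only boundedly many pieces start at a given vertex. This is because $\pi$ or $P$ must step there, and the labels at one vertex differ by at most $2b$ within a period. Since $\pi$ is a geodesic, each short cycle accounts for $O_K(1)$ pieces.

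Cutting along such a cycle and using (5) bounds the expected number of these cycles by
$$
O_K\Bigl(\sum_ja_ja_{n-j}/a_n\Bigr)=O_K(1).
$$
Letting $K\to\infty$ gives $|P|-|\pi|=o(n^{1/4})$ in probability. So the limiting distance from a uniform time $\xi$ to the hole is $Z_\xi-\min Z$.

Finally, pick two further uniform occurrences of $H$ in the filled closure. They are exchangeable with the marked one, and by Lemma 8 they lie at asymptotically independent uniform times. Hence $d(\xi,\xi')$ has the law of $Z_\xi-\min Z$. By (B3) and the inequality $d\le D$, we conclude that $d=D$. ∎

### 4.2 Tight occurrences

From now on $g\ge1$, and $H$ has perimeter $2m=2(2g-1)b$. Let $\lambda_K$ be the density of $K$-tight occurrences of $H$ given by Lemma 8. It is non-increasing in $K$.

**Lemma 10.** $\lim_K\lambda_K\le R^{b-1-m}/\kappa$.

*Proof.* By Proposition 9, planar maps with $n$ faces and an ordered pair of $K$-tight occurrences have total weight at least $(\lambda_K^2-o(1))n^2F_{0,n}$.

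Discard the pairs that overlap or share an edge, of which each map has $O(n)$. Discard also the pairs separated by a cycle of length at most $2m$ with more than $K$ faces on each side. By (5), the latter have total weight
$$
O\Bigl(\sum_{K<j<n-K}a_ja_{n-j}\Bigr)=O(K^{-1/2})\,n^2F_{0,n}.
$$
Delete the interiors of a remaining pair. In the resulting annulus, the two contours are the only separating cycles of length at most $2m$.

Onto each contour glue a small annulus of the kind counted by (5) with $k=l=c=m$. As the bound on its size grows, the total weight of the choices at each contour tends to $R^{2m}$.

Let $A'$ be one of the two end pieces, including its marked face. If $A$ contains that marked face but not the other, then (2) gives $p(A\cup A')\le p(A)$. Applying this at both ends shows that separating cycles have length at least $2m$. It also shows that $A'$ is the largest small disc of perimeter $2m$ around its marked face, so the gluing is injective. The argument of Lemma 5 shows that the other cycles have length at least $2b$.

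The glued maps are thus counted by $(1+r)^{2m}/(2m)$. Therefore
$$
\bigl(\lambda_K^2-O(K^{-1/2})\bigr)\,R^{4m}\,n^2F_{0,n}\le(1+o(1))\,R^{2m-1}a_n ,
$$
and Proposition 6 gives the claim. ∎

## 5 The higher-genus case

### 5.1 Gluing triples

The *scheme* of a one-face map is obtained by pruning leaves and smoothing vertices of degree two. We recall from [Ch2] that gluing three vertices of a one-face map, in the cyclic order that leaves a single face, raises the genus by one. A one-face map of genus $g$ with cubic scheme arises from a tree by $g$ successive gluings in exactly $2^gg!$ ways. Almost all large one-face maps of genus $g$ have a cubic scheme. We apply this to two models.

**Mobiles.** A *tripod* is a tree that satisfies the rules for mobiles and has three dangling half-edges of charge $0$ at black vertices. These lie either at one black vertex, or at three black vertices adjacent to a common white component. The total weight of tripods is
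$$
\tfrac16\bigl(\Phi''(r_c)+W''(\kappa)\Phi'(r_c)^3\bigr)=\chi/6 .
$$
Fix a childless block $\tau$ of weight $w_\tau>0$. Its copies in $\mathfrak t_n$ are equidistributed with density $w_\tau/\kappa$. Choose $g$ triples of copies and delete them. Attach a tripod to each triple in turn, in one of the three ways that leave a single face.

With high probability the result is a mobile of genus $g$ with cubic scheme. Allowing for the multiplicity $2^gg!$ and summing over tripods, the mobiles obtained have total weight at least
$$
(1-o(1))\,\frac{T_n}{g!}\Bigl(\frac{\chi n^3}{24\kappa^3}\Bigr)^g. \tag{6}
$$
For fixed tripods, the $3g$ marked positions are asymptotically independent and uniform. Lemma 8 holds for the new closure with the same densities, since only $o(n)$ of the bounded subtrees in its proof are affected.

**Labelled trees.** Take a uniform plane tree with $n$ edges and independent uniform label increments in $\{-1,0,1\}$. Glue $g$ triples of uniform vertices, keeping the increments. Join each corner to its successor, and join the corners of minimal label to an extra vertex $\rho$. This gives a quadrangulation of genus $g$. For this model we set $\sigma^4=8/9$. The analogues of Proposition 7 and of the convergence in Proposition 9 are then the theorems of [LG2, Mi].

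**The limit.** In both models, the marked times cut the circle into $3g$ closed intervals. Let $\Gamma$ be the fundamental group of the surface. The universal cover of the one-face map consists of one copy of the tree for each $\gamma\in\Gamma$. We parametrize it by the product $\Omega$ of $\Gamma$ with the disjoint union of the intervals. Each face of the cover, which we call a *tile*, is a cyclic concatenation of $3g$ intervals from various copies. Consecutive intervals meet at *junctions*.

There is a unique real cohomology class $\omega$ such that $Z'(\gamma,t)=Z_t+\omega(\gamma)$ is continuous around every tile. Let $\tilde D$ be the largest pseudo-metric on $\Omega$ that is at most $D_{Z'}$ on each tile and vanishes on $\sim$ within each copy. We define $\mathbf X_g$ as the quotient of $(\Omega,\tilde D)$ by $\Gamma$, equipped with the image of Lebesgue measure.

For a homology class $h$, let $\ell(h)$ be the infimum of $\tilde D(y,\gamma y)$ over all $y$ and all $\gamma$ in the class $h$. Put
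$$
B=\{\eta\in H^1(\mathbb R):\eta(h)\le\ell(h)\text{ for all }h\}.
$$
Let $\mathcal V$ be the volume of $B$, normalized so that the integer lattice has covolume one.

### 5.2 Convergence of distances

**Proposition 11.** *In both models the distance in the universal cover, divided by $\sigma n^{1/4}$, converges locally uniformly to $\tilde D$. The rescaled systole stays bounded away from zero in probability. The rescaled minimal length in each class $h$ converges to $\ell(h)$, and the rescaled map converges to $\mathbf X_g$.*

*Proof.* By Skorokhod's theorem we may assume that the coding functions, the marked times and the planar distances converge almost surely. As in Proposition 9, every subsequence has a further subsequence with a limit $d\le\tilde D$. We must show that $d=\tilde D$.

Call $t$ a *record* if $Z_t$ is the minimum of $Z$ between $t$ and one end of its interval. By (B1) and (B2), a record is $\sim$-equivalent to no other time, and a time at $D$-distance zero from a record is a record.

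In the real tree coded by $Z'$ on a tile, the records code the finite subtree spanned by the junctions and the root. These subtrees are joined at the junctions three at a time. They form a locally finite graph $\Sigma$, the *seam*, on which $\Gamma$ acts freely. Each edge of $\Sigma$ is parametrized by $Z'$ and is the limit of part of a ray starting at a junction.

Call an arc *inner* if it joins two corners of one interval without passing over a marked position. Inner arcs are common to the planar closure and the genus-$g$ closure. In both closures, the ends of all other arcs accumulate only at records.

*Step 1: away from the seam.* Let $y$ not be a record. Short paths from $y$ use only inner arcs. So they stay in one copy, and $d\ge D$ near $y$.

Conversely, suppose the interval realizing $D_Z(s,t)$ contains a marked time. Then there is a record within $D$-distance $D_Z(s,t)$ of $s$. Hence short chains defining $D$ near $y$ are also admissible for $\tilde D$. Therefore $d=D=\tilde D$ near $y$.

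*Step 2: short paths on the seam.* Consider paths of length $o(n^{1/4})$ that start near a record. Each maximal run of inner arcs is a short path in the planar closure starting near a record. So all vertices of the path have their corners near records.

By (B2), the corners of one such vertex are near a single time. The vertex thus has a position on $\Sigma$, up to $o(1)$. The two ends of an arc are at $D_{Z'}$-distance $o(1)$, so this position moves in vanishing increments. Along an edge of $\Sigma$ the position is given by the label, which changes by a bounded amount per edge of the path. Hence the position is constant in the limit.

By Steps 1 and 2, $d$ and $\tilde D$ vanish on the same pairs and induce the same topology. By compactness there is also an $\varepsilon>0$ with the following property for large $n$. A path shorter than $\varepsilon n^{1/4}$ meets boundedly many copies and does not join a vertex to one of its translates. This gives the bound on the systole.

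*Step 3: the seam is locally geodesic.* Let $y$ be an interior point of an edge of $\Sigma$. We claim that $d(y',y'')\ge|Z'(y')-Z'(y'')|$ for $y',y''$ on this edge near $y$. For quadrangulations this is clear, since labels change by $\pm1$ along each edge.

For mobiles, let $P$ be the ray along this edge. Take a geodesic between two points of $P$ near $y$, and cut it at its visits to $P$. The closed curves formed by the pieces and $P$ stay close to $y$.

Now consider the part of the lifted mobile spanned by the tripods and by one corner of minimal label in each tile. It is connected and unbounded, and it reaches every hole and both ends of $P$. Its limit consists of vertices of $\Sigma$ and of times that are $\sim$-equivalent to other times. By Steps 1 and 2 it stays at positive distance from $y$. So the closed curves enclose no hole and neither end of $P$. The claim follows from Lemma 3(2).

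*Step 4: conclusion.* Take a $d$-geodesic. Off the seam, its $d$-length and $\tilde D$-length agree by Step 1. Near an interior point of an edge of $\Sigma$, replace the part between its first and last visit to that edge by a segment of the edge. By Step 3, the $\tilde D$-length of this segment is at most the $d$-length of the part removed. The geodesic meets finitely many vertices of $\Sigma$, each once. Hence $\tilde D\le d$.

Paths of length $O(n^{1/4})$ meet boundedly many copies. The remaining claims follow from this and from the equidistribution of vertices. ∎

### 5.3 Multiplicities

For a mobile constructed in Section 5.1, let $\Pi$ be the number of mobile structures on its closure.

**Lemma 12.** *Along with the convergence of Proposition 11,*
$$
\limsup_n\frac{\Pi}{(\sigma n^{1/4}/2)^{2g}}\le\mathcal V .
$$

*Proof.* Fix a homology class $h$ and a finite chain that almost realizes $\ell(h)$. In the closure it gives a closed path made of pieces of rays, run alternately forwards and backwards, and joined by paths of length $o(n^{1/4})$.

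In units of $\sigma n^{1/4}$, the backward and forward lengths have sum close to $\ell(h)$ and difference close to $\omega(h)$. Forward pieces have zero slack. By Lemma 3(3), we obtain a directed closed path in the class $h$ with slack at most
$$
\tfrac12\bigl(\ell(h)+\omega(h)+o(1)\bigr)\sigma n^{1/4}.
$$
Any other mobile with the same closure gives this path non-negative slack. Its difference class $\eta$ thus satisfies
$$
-\frac{2\eta(h)}{\sigma n^{1/4}}-\omega(h)\le\ell(h)+o(1).
$$
Finitely many classes $h$ cut out a polytope whose volume is arbitrarily close to $\mathcal V$. By Lemma 4(2), distinct mobiles have distinct integer classes $\eta$. Counting lattice points finishes the proof. ∎

### 5.4 Proof of Theorem 2

For a quadrangulation $Q$, let $B(Q)$ be the set of real cohomology classes whose value on every closed path is at most its length.

The increments of a labelled one-face map define an integer class $\omega$. On the closure $Q$, this class is represented by a cocycle with values $\pm1$. Hence $\omega\in B(Q)$, and $Q$ is bipartite exactly when $\omega$ is even. Every vertex has a descending path to $\rho$. So the labels on the universal cover are necessarily
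$$
v\mapsto\min_\gamma\bigl(d(v,\gamma\rho)+\omega(\gamma)\bigr),
$$
and $(Q,\rho,\omega)$ determines the one-face map.

Conversely, let $Q$ be bipartite and let $\omega$ be an even class in the interior of $B(Q)$. The labels above then differ by $\pm1$ along each edge. Every descending path is finite, and the local minima are exactly the lifts of $\rho$. The construction of [CMS] uses only these properties, so it produces a preimage. The number $\Pi(Q)$ of preimages of $(Q,\rho)$ therefore lies between the numbers of even classes in the interior of $B(Q)$ and in $B(Q)$.

By Proposition 11, $B(Q)/(\sigma n^{1/4})$ converges to $B$. The outer inclusion follows by using finitely many classes $h$. For the inner inclusion, cut a long closed path into pieces of large fixed rescaled length, and close each piece through a base point. The resulting loops lie in finitely many classes, and the added length is an arbitrarily small fraction of the total. Hence
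$$
\Pi(Q)/(\sigma n^{1/4}/2)^{2g}\to\mathcal V .
$$

The class $\omega$ is even when the labels within each triple have equal parity. For two vertices at tree distance $j$, the variable $(-1)^{\text{label difference}}$ has mean $(-1/3)^j$. A second moment computation shows that both parities are equidistributed along the contour. So $\omega$ is even with probability tending to $4^{-g}$, asymptotically independently of the limit.

The labelled one-face maps of genus $g$ outnumber the labelled trees by a factor $\sim(n^3/12)^g/g!$. Let $Q_n$ be a uniform bipartite quadrangulation of genus $g$. Sum $\phi/\Pi$ over the one-face maps with even $\omega$ and $\Pi\ge\delta(\sigma n^{1/4}/2)^{2g}$. For all but countably many $\delta>0$ this gives
$$
\frac{t_g}{t_0}\,\mathbb E\Bigl[\phi(Q_n)\,\mathbf 1_{\{\Pi(Q_n)\ge\delta(\sigma n^{1/4}/2)^{2g}\}}\Bigr]\longrightarrow\frac1{g!}\Bigl(\frac1{12\sigma^2}\Bigr)^g\,\mathbb E\Bigl[\frac{\phi(\mathbf X_g)}{\mathcal V}\mathbf 1_{\{\mathcal V\ge\delta\}}\Bigr].
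$$
Here $12\sigma^2=8\sqrt2$, and $Q_n$ converges to $\mathbf S_g$ by [BM, Theorem 1.1].

It remains to remove the cutoff. By [Be, Lemma 21], the systole $s$ of $Q_n$ is at least of order $n^{1/4}$ in probability.

A real cycle in a non-zero integer class has length at least $s$. Indeed, write it as an integer cycle plus the boundary of a real function on the faces. Rounding that function at a uniform random threshold gives an integer cycle with the same expected length.

By Minkowski's theorem, the polar body of $B(Q_n)$ therefore has volume at most $(2/s)^{2g}$. By Mahler's inequality, $B(Q_n)$ has volume at least a constant times $s^{2g}$. By van der Corput's theorem, the same bound holds for the number of even classes in its interior. We may thus let $\delta\to0$. ∎

### 5.5 Proof of Theorem 1

Let $\phi\ge0$ be bounded and continuous, and fix $K$. Consider the mobiles $\mathfrak u$ with $n-|H|$ black vertices whose closure has systole at least $\log n$. Let $\mathfrak m(\mathfrak u)$ be the filled closure, and let $N_K$ be its weighted number of $K$-tight occurrences of $H$. By Lemma 5, for large $n$,
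$$
F_{g,n}\,\mathbb E[\phi(\mathfrak m_{g,n})]\ge\sum_{\mathfrak u}\frac{w(\mathfrak u)\,\phi(\mathfrak m(\mathfrak u))}{N_K(\mathfrak m(\mathfrak u))\,\Pi(\mathfrak u)},
$$
where $w(\mathfrak u)$ is the weight of the mobile.

Restrict the sum to the mobiles counted in (6). Filling the hole changes distances by $O(1)$. Apply Fatou's lemma, using Proposition 11 for the numerator and Lemmas 8 and 12 for the denominator. Since $T_n\sim nF_{0,n}R^{2b-1}/\kappa$, we get
$$
\liminf_n\frac{F_{g,n}\,\mathbb E[\phi(\mathfrak m_{g,n})]}{F_{0,n}\,n^{5g/2}}\ge\frac{R^{2b-1}}{\kappa\lambda_K}\,\frac1{g!}\Bigl(\frac{\chi}{6\kappa^3\sigma^2}\Bigr)^g\,\mathbb E\Bigl[\frac{\phi(\mathbf X_g)}{\mathcal V}\Bigr].
$$
As $K\to\infty$, Lemma 10 bounds the first factor from below by $R^{m+b}=R^{2gb}$. The definition of $\sigma$ gives
$$
\frac{R^{2b}\chi}{6\kappa^3\sigma^2}=\frac{\Theta}{4}.
$$
By Theorem 2, the right-hand side is then at least
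$$
\frac{t_g}{t_0}\,(2\sqrt2\,\Theta)^g\,\mathbb E[\phi(\mathbf S_g)].
$$
The prefactor is exactly the one in Proposition 6. Hence
$$
\liminf_n\mathbb E[\phi(\mathfrak m_{g,n})]\ge\mathbb E[\phi(\mathbf S_g)].
$$
Applying this also to $\sup\phi-\phi$ proves the convergence.

Finally, repeat the argument with $\phi$ replaced by the indicator that the systole exceeds $\varepsilon n^{1/4}$. Proposition 11 shows that the lower limit of this probability tends to $1$ as $\varepsilon\to0$. In particular, $\mathfrak m_{g,n}$ has girth at least $2b$ with probability tending to one, and conditioning on this event does not change the limit. ∎
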